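\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\mc}{\mathcal}
\newcommand{\ms}{\mathsf}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{{\bf 1}}
\newcommand{\bz}{{\bf z}}
\newcommand{\bw}{{\bf w}}
\DeclareMathOperator{\SLE}{SLE}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\title{$\SLE_\kappa(\rho)$ and the Kac table}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We realize the whole Kac table of degenerate boundary fields by Schramm-Loewner Evolutions, at every central charge $c\le 1$. Consider an $\SLE_\kappa(\rho)$, $\rho>-2$, whose force point starts next to its seed. We prove that the law of its hull satisfies the null-vector (BPZ) equation with label $(r,s)$, of order $rs$, when $\rho=2(r-2)-(s-1)\kappa/2$, and that it satisfies no such equation for other values of $\rho$. More precisely, the module that it generates is the highest-weight submodule of a Feigin-Fuchs module. Rational values of $\kappa$ are included. As examples, the frontier of a Brownian excursion is degenerate at level six, and the left passage probability of $\SLE_\kappa(-\kappa/2)$ is found in closed form.

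The proof shows that the defect in a null-vector equation at the force point gives a martingale, which vanishes when the force point is swallowed.
\end{abstract}

\tableofcontents

\section{Introduction}

In the Conformal Field Theory of Belavin, Polyakov and Zamolodchikov \cite{BPZ}, the degenerate fields are arranged in a two-dimensional array, the Kac table. A pair $(r,s)$ of positive integers determines a weight $h_{r,s}$ and an element $\Delta_{r,s}$ of the enveloping algebra of the Virasoro algebra. The correlators of the field $\phi_{r,s}$ are postulated to solve the differential equation of order $rs$ encoded by $\Delta_{r,s}$. One would like to know which random object, if any, stands behind each of these equations.

For the entries $(2,1)$ and $(1,2)$ the answer is Schramm's $\SLE_\kappa$ and its dual $\SLE_{16/\kappa}$, and the equation is It\^o's formula \cite{Sch00,BB,FW}. Dub\'edat \cite{DubFus} proved a fusion rule for SLE partition functions, and deduced that $n$ curves issued from a common point account for the entry $(n+1,1)$. To our knowledge, the later results on higher-order equations for SLE and lattice models also stay on the edge of the table; see in particular \cite{KP,KLPR,KPS,Cai}. For the interior of the table, contour integral solutions have long been available \cite{DF}, but without a probabilistic meaning. The last section of \cite{DubFus} proposes to collapse $r-1$ seeds of $\SLE_\kappa$ and $s-1$ seeds of $\SLE_{16/\kappa}$. It shows, for irrational $\kappa$, that a regular enough solution of the second-order equations would yield a solution for $\Delta_{r,s}$. It leaves open both the construction of such solutions and their interpretation in terms of SLE.

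Here we construct the collapsed object for all labels. Let an $\SLE_\kappa(\rho)$, $\rho>-2$, start from $x$ with its force point at $x^+$, and run it until it swallows a second boundary point. Our main result, Theorem \ref{Thm:main}, is that if
\begin{equation}\label{eq:rho}
\rho=2(r-2)-(s-1)\frac\kappa2,
\end{equation}
then {\em every} observable of the resulting hull satisfies the BPZ equation $\Delta_{r,s}$ at $x$. There is no arithmetic condition on $\kappa$ and no regularity assumption. Exchanging $\kappa$ and $16/\kappa$ when needed, one reaches every entry of the table, apart from copies of the identity field, which correspond to the empty hull (Corollary \ref{Cor:table}).

Theorem \ref{Thm:module} is the converse. For each $\rho>-2$ it determines all the Virasoro relations satisfied by the hull: they are those of the vacuum vector in a Feigin-Fuchs module. In particular there are none unless \eqref{eq:rho} holds for some $(r,s)$. Thus the weight alone does not decide which singular vectors vanish. The frontier of a Brownian excursion has $c=0$ and weight $1=h_{3,2}=h_{1,4}$; it satisfies the sixth-order equation $\Delta_{3,2}$, and not the fourth-order equation $\Delta_{1,4}$. As a concrete application, the left passage probability of $\SLE_\kappa(\rho)$ solves an ODE of order $rs$ (Theorem \ref{Thm:Schramm}), which we integrate for the first interior entry, $(2,2)$.

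Several ingredients are borrowed. The expansion in Lemma \ref{Lem:fus} follows the elimination argument of \cite[Section 3]{DubFus}. Obtaining smoothness from a flow in the spectator directions and from an ODE in the remaining one is an idea of \cite[Section 4]{DubFus}. The reading of $\rho$ as a free field charge is standard \cite{Cardy}, and Fock modules were used by Kyt\"ol\"a \cite{Kyt} to study local martingales of SLE. Whether singular vectors vanish has also been investigated for Liouville theory, where $c>25$ \cite{BW,WX}, and for the SLE loop measure \cite{BJ}. The new step is Proposition \ref{Prop:force}, which gives a null-vector equation at a force point, from which no curve is grown.

The scope is as follows. We treat observables of a single hull in a simply-connected domain. We reach the collapsed object directly, and do not construct the system in which all $r+s-2$ seeds are at distinct points.

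Section 2 defines the process and its observables, and outlines the argument in the simplest case. Section 3 contains the algebra and Section 4 the estimates. The main theorems are proved in Section 5. Section 6 deals with passage probabilities, and Section 7 returns to the Kac table.

\section{An SLE next to a degenerate point}

\paragraph{Charges.}
Fix $\kappa>0$ and set
\begin{equation}\label{eq:param}
\tau=\frac4\kappa,\qquad c=13-6(\tau+\tau^{-1}),\qquad h(\alpha)=\frac{\alpha(\alpha+\tau-1)}\tau,\qquad \alpha_{r,s}=\frac{(r-1)\tau-(s-1)}2 .
\end{equation}
A real point of {\em charge} $\alpha$ has weight $h(\alpha)$, and the Kac weights are $h_{r,s}=h(\alpha_{r,s})$. The {\em Coulomb function} of distinct real points $y_j$ with charges $\lambda_j$ is $\prod_{i<j}|y_i-y_j|^{2\lambda_i\lambda_j/\tau}$.

A force point with parameter $\rho$ has charge $\rho/\kappa$. A seed of $\SLE_\kappa$ has charge $\alpha_{2,1}=\tau/2$ and a dual seed has charge $\alpha_{1,2}=-1/2$, so they act on a neighboring curve as force points with parameters $2$ and $-\kappa/2$. This explains \eqref{eq:rho}: it is the total force felt by the leftmost of $r-1$ seeds, in the presence of $s-1$ dual seeds.

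\paragraph{The process.}
Throughout we assume
\begin{equation}\label{eq:range}
\rho>-2,\qquad \rho+\rho'<\frac\kappa2-2,
\end{equation}
and write $\alpha=\rho/\kappa$, $\beta=\rho'/\kappa$. For $x\le y<q$ put
$$R=y-x,\qquad D=q-x,\qquad \ell=q-y.$$
The $\SLE_\kappa(\rho,\rho')$ started from $(x,y,q)$ is given by
\begin{equation}\label{eq:SDE}
dX_t=\sqrt\kappa\,dB_t-\Big(\frac\rho{R_t}+\frac{\rho'}{D_t}\Big)dt,\qquad dY_t=\frac{2\,dt}{R_t},\qquad dQ_t=\frac{2\,dt}{D_t},\qquad \partial_tg_t=\frac2{g_t-X_t}.
\end{equation}
Since $\rho>-2$, $R_t$ reflects instantaneously if it reaches $0$, and $\int dt/R_t$ is locally finite. This defines a strong Markov process up to the time $T$ at which $D_t$ reaches $0$; see \cite{LSW} and \cite[Section 2]{MS}. The second condition in \eqref{eq:range} makes $T$ finite (Lemma \ref{Lem:life}). Its hull is the set of points swallowed by time $T$. We call the process {\em fused} if $y=x$.

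The main example is $\kappa<8$, $\rho'=\kappa-6-\rho$. Then \eqref{eq:SDE} is the chordal $\SLE_\kappa(\rho)$ from $x$ to $q$, observed until it separates $q$ from $\infty$ \cite{SW}. The complement of the hull is the component on the left of the curve that has $\infty$ on its boundary.

We denote by $\mc Z$ the Coulomb function of $x,y,q$ with charges $\tau/2,\alpha,\beta$, and by $\bar{\mc Z}$ its fused version:
$$\mc Z=R^\alpha D^\beta\ell^{2\alpha\beta/\tau},\qquad \bar{\mc Z}=D^{2\bar\alpha\beta/\tau},\qquad \bar\alpha=\alpha+\frac\tau2=\frac{\rho+2}\kappa .$$
Condition \eqref{eq:rho} says that $\bar\alpha=\alpha_{r,s}$.

\paragraph{Observables.}
A {\em spectator} is a pair $(z,\mu)$, either in the bulk ($z\in\H$, $\mu\in\C$) or on the boundary ($z<x$, $\mu\in\R$). Until it is swallowed, it evolves as $(g_t(z),\mu+\log g_t'(z))$. We also keep a real coordinate $a$, which evolves as $a+2t$ and records the half-plane capacity. Write $\bz=(a,z_1,\mu_1,\dots,z_n,\mu_n)$. An {\em observable} is a function of the initial condition of the form
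\begin{equation}\label{eq:obs}
f=\E\big[\Phi(X_T,\bz_T)\,\ind_{\{\text{no spectator is swallowed by time }T\}}\big],
\end{equation}
where $\Phi$ is Borel and the same expectation with $|\Phi|$ is locally bounded. Observables determine the law of the hull. Spectators with conformal weights correspond to functions $\Phi$ that are exponential in the $\mu_i$.

\paragraph{The simplest case.}
This paragraph is only an outline. Take $\kappa<4$ and $\rho=-\kappa/2$, so that $y$ has the charge of a dual seed. By the Markov property, $\mc Zf$ solves the second-order equation at $x$. We claim that it also solves the dual second-order equation at $y$. Let $\mc ZU$ be the defect in that equation. Since deformations at $x$ and $y$ commute, $g_t'(y)^2U$ is a local martingale along the process. The ratio $g_t'(y)/\ell_t$ decreases. So if $\ell^2U$ is under control and tends to $0$ with $R$, then optional stopping at the swallowing time of $y$ gives $U=0$. Letting $x\to y$ in the two second-order equations produces the fourth-order equation $\Delta_{2,2}$.

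The order of the equation at $y$ plays no role in this outline. We will apply it to a force point of any degenerate charge.

\section{Algebraic lemmas}

\subsection{Singular vectors and Fock modules}

We refer to \cite{FF,IK} for the following facts. Let $\mc U$ be the enveloping algebra of the span of the Virasoro generators $L_{-k}$, $k\ge1$, graded by assigning level $k$ to $L_{-k}$. The Verma module $M(c,h)$ is a free $\mc U$-module on a highest-weight vector $e_0$. For $r,s\ge1$ there is $\Delta_{r,s}=L_{-1}^{rs}+\cdots\in\mc U$, of level $rs$, such that $\Delta_{r,s}e_0\in M(c,h_{r,s})$ is killed by all $L_k$, $k>0$. Its coefficients are Laurent polynomials in $\tau$, and $\Delta_{r,s}(\tau)=\Delta_{s,r}(1/\tau)$. For instance $\Delta_{2,1}=L_{-1}^2-\tau L_{-2}$. If $\tau$ is irrational, $\mc U\Delta_{r,s}e_0$ is the only nonzero proper submodule of $M(c,h_{r,s})$.

The Fock (or Feigin-Fuchs) module $\mc F_\alpha=\C[p_1,p_2,\dots]$ is a Virasoro module of central charge $c$, in which $1$ is a highest-weight vector of weight $h(\alpha)$. The generators $L_{-k}$ act by
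\begin{equation}\label{eq:Fock}
L_{-k}=\sum_{m\ge1}m\,p_{m+k}\partial_{p_m}+\frac1\tau\Big(\sum_{m=1}^{k-1}p_mp_{k-m}+\big((k-1)(\tau-1)-2\alpha\big)p_k\Big).
\end{equation}
Let $\mc N_\alpha=\{P\in\mc U:P\cdot1=0\}$, the kernel of the morphism $M(c,h(\alpha))\to\mc F_\alpha$. At level $n$, the determinant of this morphism is a nonzero multiple of
$$\prod_{rs\le n}(\alpha-\alpha_{r,s})^{\pi(n-rs)},$$
where $\pi$ counts integer partitions \cite{TK,FF,Fre}. We will use three consequences.
\begin{itemize}
\item[(N1)] $\mc N_\alpha=0$ unless $\alpha=\alpha_{r,s}$ for some $r,s\ge1$.
\item[(N2)] For irrational $\tau$, $\mc N_{\alpha_{r,s}}=\mc U\Delta_{r,s}$, since it is a nonzero proper submodule. By continuity, $\Delta_{r,s}\in\mc N_{\alpha_{r,s}}$ for all $\tau>0$.
\item[(N3)] For any $\tau>0$, $\mc N_\alpha=\mc U\Delta_{r,s}$ if $(r,s)$ minimizes $rs$ among the labels with $\alpha_{r,s}=\alpha$.
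\end{itemize}
For (N3) with rational $\tau$, note that the morphism is bijective below level $rs$. Its image is therefore the {\em Kac module}, defined as the submodule of $\mc F_{\alpha_{r,s}}$ generated by the vectors of level less than $rs$. By the structure theorem of \cite{FF}, this module has the same character as $M(c,h_{r,s})/\mc U\Delta_{r,s}e_0$; see \cite{MRR,McS}. The proof of Theorem \ref{Thm:main} does not use (N3).

We now recall how $\mc U$ acts by differential operators. Suppose we are given real marked points $y_j$ with weights $h_j$, and spectators. For a real rational function $v(\zeta)=O(1/\zeta)$ without poles at these points, set
$$\ms V[v]=\sum_j\big(v(y_j)\partial_{y_j}+h_jv'(y_j)\big)+\ms V_\bz[v],\qquad
\ms V_\bz[v]=\sum_i\big(v(z_i)\partial_{z_i}+v'(z_i)\partial_{\mu_i}\big)+\big(\lim_{\zeta\to\infty}\zeta v(\zeta)\big)\partial_a,$$
where the complex conjugate terms are added for bulk spectators. Then $[\ms V[v],\ms V[w]]=\ms V[vw'-wv']$. If $y$ is one further real point, the operators
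\begin{equation}\label{eq:Ward}
L^y_{-1}=\partial_y,\qquad L^y_{-k}=-\ms V[(\zeta-y)^{1-k}]\quad(k\ge2)
\end{equation}
define a representation $P\mapsto P^y$ of $\mc U$. The BPZ equation at $y$ is $\Delta^y_{r,s}\psi=0$.

\begin{Lem}\label{Lem:Coulomb}
Let $\psi$ be a Coulomb function with charge $\alpha$ at $y$ and charges $\lambda_j$ at points $y_j$. For $P\in\mc U$, $\psi^{-1}P^y\psi$ is the polynomial $P\cdot1\in\mc F_\alpha$ evaluated at $p_k=\sum_j\lambda_j(y_j-y)^{-k}$. In particular $\Delta^y_{r,s}\psi=0$ if $\alpha=\alpha_{r,s}$.

Conversely, let $P$ involve only levels at most $n$. If $P^y\psi$ vanishes at some configuration whenever $(\lambda_1,\dots,\lambda_n)$ lies in a given nonempty open set, then $P\in\mc N_\alpha$.
\end{Lem}
\begin{proof}
Put $u_j=y_j-y$. On translation invariant functions, $L^y_{-k}=-\sum_j(u_j^{1-k}\partial_{u_j}+(1-k)h(\lambda_j)u_j^{-k})$ for all $k\ge1$. Its first-order part sends $p_m$ to $mp_{m+k}$. Moreover
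$$\partial_{u_j}\log\psi=\frac{2\lambda_j}\tau\Big(\frac\alpha{u_j}+\sum_{i\ne j}\frac{\lambda_i}{u_j-u_i}\Big),\qquad \frac{u_j^{1-k}-u_i^{1-k}}{u_j-u_i}=-\sum_{m=1}^{k-1}u_j^{-m}u_i^{m-k}.$$
Symmetrizing the double sum gives
$$\psi^{-1}L^y_{-k}\psi=-\frac{2\alpha}\tau p_k+\frac1\tau\sum_{m=1}^{k-1}p_mp_{k-m}+(k-1)\sum_j\Big(h(\lambda_j)-\frac{\lambda_j^2}\tau\Big)u_j^{-k},$$
which is the multiplication term in \eqref{eq:Fock}. For the converse, $(\lambda_1,\dots,\lambda_n)\mapsto(p_1,\dots,p_n)$ is an affine bijection by Vandermonde's formula.
\end{proof}

In particular $\Delta^x_{2,1}\mc Z=0$, and the generator of $(X,Y,Q,\bz)$ is $\frac\kappa2\mc L$, where
\begin{equation}\label{eq:gen}
\mc L=\mc Z^{-1}\Delta^x_{2,1}\mc Z=\partial_x^2-\Big(\frac{2\alpha}R+\frac{2\beta}D\Big)\partial_x+\frac\tau R\partial_y+\frac\tau D\partial_q+\tau\ms V_\bz\Big[\frac1{\zeta-x}\Big].
\end{equation}

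\subsection{Commutation}

In the rest of this section $x$ has weight $h_{2,1}$, $y$ has weight $h_{r,s}$, and any other marked points and spectators are allowed. The next lemma is a form of the commutation of the Virasoro actions at two points \cite{DubLoc}. We include a direct proof.

\begin{Lem}\label{Lem:comm}
If $\psi$ is smooth and $\Delta^x_{2,1}\psi=0$, then $\psi_1=\Delta^y_{r,s}\psi$ satisfies
$$\Delta^x_{2,1}\psi_1=\frac{\tau rs}{(y-x)^2}\,\psi_1.$$
\end{Lem}
\begin{proof}
For $e=Pe_0\in M(c,h_{r,s})$ put $\langle e\rangle=P^y\psi$. Let $\xi=x-y$, $h=h_{2,1}$, and $\ms T(u)=\ms V[1/(u-\zeta)]$, where both $x$ and $y$ are left out of the marked points. Then
$$L^y_{-2}=\ms T(y)-\xi^{-1}\partial_x+h\xi^{-2},\qquad L^y_{-3}=\ms T'(y)-\xi^{-2}\partial_x+2h\xi^{-3}.$$
Let $S=\sum_{m\ge-1}\xi^{-m-2}L_m$. Pulling powers of $\xi$ out of the brackets, define
$$\Theta(e)=\ms T(x)\langle e\rangle+\langle Se\rangle,\qquad \Gamma(e)=\partial_x^2\langle e\rangle-\tau\Theta(e).$$
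The hypothesis reads $\Gamma(e_0)=0$, and the conclusion reads $\Gamma(\Delta_{r,s}e_0)=0$. Since $L_{-1},L_{-2}$ generate $\mc U$, it suffices to show that they preserve the kernel of $\Gamma$.

We have $[S,L_{-1}]=\partial_yS$, hence $\Gamma(L_{-1}e)=\partial_y\Gamma(e)$. Next, the Virasoro relations and a partial fraction decomposition give respectively
\begin{align*}
[S,L_{-2}]&=\xi^{-1}L_{-3}+2\xi^{-2}L_{-2}+2\xi^{-2}S-\xi^{-1}\partial_xS+\tfrac c2\xi^{-4},\\
[\ms T(x),\ms T(y)]&=2\xi^{-2}(\ms T(x)-\ms T(y))-\xi^{-1}(\ms T'(x)+\ms T'(y)).
\end{align*}
Moving $L^y_{-2}$ to the left, we obtain
\begin{align*}
\Theta(L_{-2}e)&=(L^y_{-2}+2\xi^{-2})\Theta(e)+\big(-3\xi^{-3}\partial_x+(4h+\tfrac c2)\xi^{-4}\big)\langle e\rangle,\\
\partial_x^2\langle L_{-2}e\rangle&=(L^y_{-2}+2\xi^{-2})\partial_x^2\langle e\rangle+\big(-(2+4h)\xi^{-3}\partial_x+6h\xi^{-4}\big)\langle e\rangle.
\end{align*}
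By \eqref{eq:param}, $2+4h=3\tau$ and $6h=\tau(4h+\frac c2)$. Therefore $\Gamma(L_{-2}e)=(L^y_{-2}+2\xi^{-2})\Gamma(e)$.
\end{proof}

\subsection{Fusion}

Unlike the fusion lemma of \cite{DubFus}, the following statement does not assume the equation at $y$. It computes the leading term of the defect in that equation.

\begin{Lem}\label{Lem:fus}
Let $\alpha=\alpha_{r,s}$, with $r\tau-s>-1$. Let $\psi=R^\alpha\phi$, where $\phi$ is smooth in $R=y-x$, $y$ and the other variables, up to $R=0$. Put $\phi_0=\phi|_{R=0}$. If $\Delta^x_{2,1}\psi=0$, then
$$\Delta^y_{r,s}\psi=R^{\alpha+s}\big(C_{r,s}\,\Delta^y_{r+1,s}\phi_0+O(R)\big),$$
where $C_{r,s}\neq0$ depends only on $r,s,\tau$. On the right-hand side $x$ is no longer a marked point.
\end{Lem}
\begin{proof}
{\bf Expansion.} Use the variables $(R,y)$, and write $L_{-k}$ for the operators \eqref{eq:Ward} without the point $x$. The equation at $x$ is
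$$\Big(\partial_R^2+\frac\tau R\partial_R-\frac{\tau h_{r,s}}{R^2}\Big)\psi=\tau\sum_{j\ge1}(-R)^{j-2}L_{-j}\psi .$$
So the Taylor coefficients $\phi_k$ of $\phi$ at $R=0$ satisfy
\begin{equation}\label{eq:rec}
k(k+r\tau-s)\phi_k=\tau\sum_{j=1}^k(-1)^jL_{-j}\phi_{k-j},
\end{equation}
and the factor on the left is positive for $k\ge1$. In the same variables,
$$L^y_{-k}=L_{-k}+(-R)^{1-k}\partial_R+(k-1)h_{2,1}(-R)^{-k}.$$
Hence $R^{rs-\alpha}\Delta^y_{r,s}\psi$ is smooth up to $R=0$, with Taylor series $\sum_kR^kP_k\phi_0$. Here $P_k\in\mc U$ has level $k$, depends only on $r,s,\tau$, and is continuous in $\tau>(s-1)/r$.

{\bf Identification.} Take for $\psi$ a Coulomb function with charges $\tau/2$ at $x$, $\alpha$ at $y$, and arbitrary further charges. It solves both null-vector equations, so $P_k\phi_0=0$ for all $k$. Now $\phi_0$ is a Coulomb function with charge $\alpha+\tau/2=\alpha_{r+1,s}$ at $y$, and Lemma \ref{Lem:Coulomb} gives $P_k\in\mc N_{\alpha_{r+1,s}}$. For irrational $\tau$, (N2) shows that $P_k=0$ for $k<(r+1)s$ and that $P_{(r+1)s}=C_{r,s}\Delta_{r+1,s}$. By continuity this holds for all $\tau>(s-1)/r$.

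{\bf Non-vanishing.} Suppose $C_{r,s}=0$. Take no variables other than $x,y$, and $\phi_0=e^{\lambda y}$. Then \eqref{eq:rec} defines an entire series in $R$, hence an analytic solution $\psi_\lambda$ of the equation at $x$. The function $\Delta^y_{r,s}\psi_\lambda$ is a convergent series in powers $R^\nu$ with $\nu>\alpha+s$. If it were nonzero, Lemma \ref{Lem:comm} would force its leading exponent to satisfy $h(\nu)=h_{r,s}+rs$, that is, $\nu\in\{\alpha+s,\alpha-r\tau\}$. So it vanishes, and the linearly independent functions $\psi_\lambda$, $\lambda\in\R$, all solve both equations.

But these two equations express $\partial_x^2\psi$ and $\partial_y^{rs}\psi$ through derivatives of lower total order. An analytic solution is thus determined by its derivatives of order at most $rs$ at one point, and the solution space has finite dimension. This is a contradiction.
\end{proof}

\section{Regularity}

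\subsection{Lifetime}

\begin{Lem}\label{Lem:life}
Almost surely $T<\infty$ and $D_t\to0$ as $t\to T$; this remains true if a nonnegative drift is added to $X$. For the process \eqref{eq:SDE}, the laws of $T/D_0^2$ and $(X_T-x)/D_0$ are tight, uniformly in the initial condition. For each $t_0$, $\sup_{t\le t_0\wedge T}D_t$ has moments of all orders.
\end{Lem}
\begin{proof}
Let $\Sigma=R+\frac{\rho+2}2\ell$, which is comparable to $D$, and $m=\rho+\rho'+2<\kappa/2$. Then
$$d\Sigma=-\sqrt\kappa\,dB+\frac mD\,dt,\qquad d\log\ell=-\frac{2\,dt}{RD}.$$
A nonnegative drift in $X$ only lowers the drift of $\Sigma$. Choose $\nu\in(0,1)$ with $m<\frac\kappa2(1-\nu)$. The drift of $\Sigma^\nu$ is at most
$$\nu\Sigma^{\nu-2}\Big(m\frac\Sigma D-\frac\kappa2(1-\nu)\Big).$$
This is always at most $CD^{\nu-2}$. It is at most $-c_1D^{\nu-2}$, with $c_1>0$, when $\ell/D$ is small enough, since $\Sigma/D$ is then close to $1$. The drift of $\ell^\nu$ is at most $-2\nu(\ell/D)^\nu D^{\nu-2}$. So for $A$ large, $W=\Sigma^\nu+A\ell^\nu$ has drift at most $-c_1D^{\nu-2}$ everywhere. As $W$ is comparable to $D^\nu$, we get
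$$\P\big(\sup_{t<T}D_t\ge KD_0\big)\le CK^{-\nu},\qquad \E\int_0^TD_t^{\nu-2}dt\le CD_0^\nu .$$
Both $T$ and $Q_T-q=\int_0^T2\,dt/D_t$ are bounded by a power of $\sup D_t$ times a multiple of $\int_0^TD_t^{\nu-2}dt$. This gives finiteness and tightness. It also shows that $\Sigma$ converges at $T$, necessarily to $0$. Finally the drift of $\Sigma$ is bounded on $\{\Sigma\ge1\}$, so that $\sup_{t\le t_0\wedge T}\Sigma_t\le\Sigma_0+1+Ct_0+2\sqrt\kappa\sup_{t\le t_0}|B_t|$.
\end{proof}

\subsection{Flow}

A {\em test observable} is one in which all spectators are in the bulk and $\Phi$ is smooth with compact support. We fix one until the end of the section. We use the coordinates
$$\theta=R/\ell\in[0,\infty),\qquad \bw=(y,\log\ell,\bz).$$
Let $\ms S$ and $\ms E$ be the derivatives in $y$ and $\log\ell$ in these coordinates; they translate and dilate the triple $(x,y,q)$. The original derivatives are
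\begin{equation}\label{eq:coord}
\ell\partial_x=-\partial_\theta,\qquad \ell\partial_q=\ms E-\theta\partial_\theta,\qquad \ell\partial_y=\ell\ms S+(1+\theta)\partial_\theta-\ms E .
\end{equation}
Estimates are made on a region $\Omega=\{y>-C_0,\ a>-C_0\}$, which the process never leaves. The number $C_0$ is arbitrary, and constants may depend on it and on $\Phi$.

Denote by hats the process started from $(x,y,q)=(-\theta,0,1)$. By scaling, we can realize the processes with the same $\theta$ and all values of $\bw$ simultaneously:
\begin{equation}\label{eq:scal}
T=\ell^2\hat T,\qquad X_T=y+\ell\hat X_{\hat T},\qquad g_T(\zeta)=y+\ell\,\hat g_{\hat T}\Big(\frac{\zeta-y}\ell\Big).
\end{equation}
Let $F(\bw)$ be the random variable inside the expectation in \eqref{eq:obs}.

\begin{Lem}\label{Lem:flow}
The function $F$ is smooth. On $\Omega$, it vanishes outside a deterministic set $\Omega_0$ on which $y,\ell,\bz$ are bounded and each $\im z_i$ is bounded below. Each partial derivative of $F$ is bounded on $\Omega$ by a deterministic constant. These constants and $\Omega_0$ do not depend on $\theta$.
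\end{Lem}
\begin{proof}
On the support of $\Phi$ we have $\im z_i\ge\eta$ for some $\eta>0$. The function $\im\hat g_{\hat T}$, extended by $0$ on the hull, is continuous on $\H$. So $F$ vanishes near any $\bw$ for which a spectator is swallowed. It is smooth elsewhere by \eqref{eq:scal}.

Let $\bw\in\Omega$ be in the support of $F$. Then $X_T$ and $a+2T$ are bounded. Hence $a$ and $T$ are bounded, and so are $y<q\le X_T$. For $t\le T$, $g_t(z_i)$ stays in $\{\im\zeta\ge\eta\}$, where the Loewner vector field and all its derivatives are bounded. Therefore $z_i$, $\mu_i$, $\log g_T'(z_i)$ and all the $g_T^{(k)}(z_i)$ are bounded. By \eqref{eq:scal}, every derivative of $(X_T,\bz_T)$ with respect to $\bw$ is a polynomial in $y$, $z_i$, $T$, $X_T$, $g_T^{(k)}(z_i)$ and $1/g_T'(z_i)$. For instance $\ms Sg_T=1-g_T'$ and $\ms Eg_T=g_T-y-(\zeta-y)g_T'$. The claim follows from the chain rule.
\end{proof}

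Consequently $f(\theta,\bw)=\E F(\bw)$ is smooth in $\bw$, with the same support and bounds.

\subsection{The remaining variable}

Substituting \eqref{eq:coord} in \eqref{eq:gen} gives
\begin{equation}\label{eq:Ltheta}
\ell^2\mc L=\omega^{-1}\partial_\theta\,\omega\,\partial_\theta-\theta^{-1}\ms A,
\end{equation}
where
$$\omega(\theta)=\theta^{\delta-1}(1+\theta)^{2\beta+\tau},\qquad \delta=1+2\alpha+\tau>1,\qquad
\ms A=\tau\Big(\frac{\ms E}{1+\theta}-\ell\ms S-\theta\ell^2\,\ms V_\bz\Big[\frac1{\zeta-x}\Big]\Big).$$
Note that $\ms A$ differentiates only in $\bw$.

\begin{Lem}\label{Lem:reg}
A test observable $f$ is smooth in $(\theta,\bw)$ up to $\theta=0$, and $\mc Lf=0$. For each $j$ and each multi-index ${\bf k}$ there are $C,M$ such that, on $\Omega$,
$$|\partial_\theta^j\partial_\bw^{\bf k}f|\le C\quad(\theta\le2),\qquad |(\theta\partial_\theta)^j\partial_\bw^{\bf k}f|\le C(1+R)^M\quad(\theta\ge1).$$
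\end{Lem}
\begin{proof}
In the clock $u=\kappa\int dt/\ell_t^2$, the generator is $\frac12\ell^2\mc L$. By \eqref{eq:Ltheta}, $\theta_u$ is an autonomous diffusion: a Bessel process of dimension $\delta$ with an additional bounded drift. Given its path, $\bw_u$ follows the flow $\varphi_{u,u'}$ of the time-dependent vector field $-\ms A/(2\theta_u)$. As $\int du/\theta_u$ is locally finite, $\ell$ stays positive at finite $u$, so $t=T$ corresponds to $u=\infty$.

Let $F_u$ be the function $F$ built from the path of $\theta$ after time $u$. Fix $\bw$. For $u\le u'$ close enough we have $F_u=F_{u'}\circ\varphi_{u,u'}$ near $\bw$. Differentiating the flow with respect to its initial time, we see that $u\mapsto F_u(\bw)$ is absolutely continuous, with
$$\partial_uF_u(\bw)=\frac1{2\theta_u}(\ms AF_u)(\theta_u,\bw).$$
Start from $\theta_0\ge0$, and integrate up to the hitting time $\sigma$ of $\theta_1>\theta_0$, keeping $\bw$ fixed. The Markov property and the Green function of a one-dimensional diffusion \cite[Chapter VII]{RY} give
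$$f(\theta_1,\bw)-f(\theta_0,\bw)=\E\int_0^\sigma\frac{(\ms Af)(\theta_u,\bw)}{2\theta_u}\,du
=\int_{\theta_0}^{\theta_1}\frac{d\theta}{\omega(\theta)}\int_0^\theta\omega(\theta')\,(\ms Af)(\theta',\bw)\,\frac{d\theta'}{\theta'} .$$
All integrals converge absolutely, by Lemma \ref{Lem:flow} and because $\delta>1$. We may differentiate this identity in $\bw$, so $f$ and its $\bw$-derivatives are continuous in $\theta\ge0$. Thus
\begin{equation}\label{eq:int}
\partial_\theta f(\theta,\bw)=\int_0^1v^{\delta-2}\Big(\frac{1+v\theta}{1+\theta}\Big)^{2\beta+\tau}(\ms Af)(v\theta,\bw)\,dv .
\end{equation}
The coefficients of $\ms A$ and all their derivatives are bounded on $\Omega_0$, for bounded $\theta$. So if all $\partial_\bw^{\bf k}f$ have $j$ bounded continuous derivatives in $\theta$, then by \eqref{eq:int} they have $j+1$. This proves smoothness and the first bound. The equation $\mc Lf=0$ follows by differentiating $\omega\partial_\theta f$.

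For $\theta\ge1$, write the equation as
$$(\theta\partial_\theta)^2f+\Big(\delta-2+\frac{(2\beta+\tau)\theta}{1+\theta}\Big)\theta\partial_\theta f=\theta\ms Af .$$
The operator on the left commutes with $\partial_\bw$. On $\Omega_0$, the coefficients of $\theta\ms A$ and their derivatives in $(\log\theta,\bw)$ are bounded by polynomials in $R=\theta\ell$. If $\phi''+b\phi'=k$ on an interval of length $1$, with $b$ bounded, then $\sup|\phi'|\le C(\sup|\phi|+\sup|k|)$ by the mean value theorem and Gronwall's lemma. In the variable $\log\theta$ this gives the second bound for $j=1$. Differentiating the equation gives it for all $j$.
\end{proof}

\section{Null vectors}

We first prove the equation at the force point.

\begin{Prop}\label{Prop:force}
Assume \eqref{eq:range} and $\rho=\kappa\alpha_{r,s}$. Every test observable satisfies $\Delta^y_{r,s}(\mc Zf)=0$ on $\{x<y<q\}$.
\end{Prop}
\begin{proof}
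Put $U=\mc Z^{-1}\Delta^y_{r,s}(\mc Zf)$ and $V=\ell^{rs}U$. The condition $\rho>-2$ is equivalent to $r\tau-s>-1$. By Lemma \ref{Lem:reg}, Lemmas \ref{Lem:comm} and \ref{Lem:fus} apply to $\psi=\mc Zf$. We first show that, on $\Omega$,
\begin{equation}\label{eq:V}
|V|\le C(1+R)^M,\qquad\text{and}\qquad V\to0\ \text{ uniformly as }R\to0 .
\end{equation}

{\bf Size of the defect.} By \eqref{eq:Ward} and \eqref{eq:coord}, the operator $\ell^k\mc Z^{-1}L^y_{-k}\mc Z$ is the sum of two terms. The first is a linear combination, with constant coefficients, of
$$1,\quad (1+\theta)^{-1},\quad \theta^{-k},\quad \theta^{1-k}(1+\theta)^{-1},\quad \theta^{1-k}\partial_\theta,\quad \theta\partial_\theta,\quad \ms E .$$
The second is $\ell^k$ times a vector field in $(y,\bz)$, whose coefficients are smooth functions of $(y,\bz)$. Conjugation by a power of $\ell$ only shifts $\ms E$ by a constant. Hence $V=\ms Df$, where $\ms D$ is a linear combination of products of operators of this form, with indices $k$ adding up to $rs$.

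For $\theta\ge1$, Lemma \ref{Lem:reg} gives $|V|\le C(1+R)^M$. For $\theta\le1$, it shows that $\theta^{rs}V$ has bounded derivatives of all orders in $\theta$. By Lemma \ref{Lem:fus}, $\theta^{rs}V$ vanishes to order $rs+s$ at $\theta=0$. Taylor's formula then gives
\begin{equation}\label{eq:small}
|V|\le C\theta\qquad(\theta\le1).
\end{equation}

{\bf Decay of the defect.} Fix $\theta_0\in(0,1)$. In view of \eqref{eq:small}, it remains to show that $V\to0$ uniformly on $\{\theta\ge\theta_0\}$ as $R\to0$. On this set, $R\to0$ implies $D\to0$. Write
$$f=\Phi(y,\bz)+f_1 .$$
By the tightness in Lemma \ref{Lem:life}, $T$ and $X_T-y$ tend to $0$ in probability as $D\to0$, uniformly in the initial condition. Since $\Phi$ is Lipschitz and supported where $\im z_i\ge\eta$, we get $f_1\to0$ uniformly. By Lemma \ref{Lem:reg}, all derivatives of $f_1$ in $(\log\theta,\bw)$ are bounded on $\{\theta\ge\theta_0/2,\ D\le1\}$. The interpolation inequalities on boxes of fixed size (after enlarging $C_0$) show that these derivatives also tend to $0$. Thus $\ms Df_1\to0$.

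The function $\Phi(y,\bz)$ does not depend on $\theta$ or $\ell$, and each derivative in $(y,\bz)$ appearing in $\ms D$ carries a factor $\ell$. So $\ms D\Phi=\Phi\,\ms D1+O(\ell)$. Finally $\ms D1=\ell^{rs}\mc Z^{-1}\Delta^y_{r,s}\mc Z=0$ by Lemma \ref{Lem:Coulomb}. This proves \eqref{eq:V}.

{\bf The martingale.} Lemma \ref{Lem:comm} and \eqref{eq:gen} give $\frac\kappa2\mc LU=2rs\,R^{-2}U$. Start the process in $\Omega$ with $x<y$, and let $T_y\le T$ be the first time $R_t$ reaches $0$. Since $d\log g_t'(y)=-2\,dt/R_t^2$,
$$N_t=g_t'(y)^{rs}\,U(X_t,Y_t,Q_t,\bz_t)=\Big(\frac{g_t'(y)}{\ell_t}\Big)^{rs}V(\theta_t,\bw_t)$$
is a local martingale on $[0,T_y)$. It equals $0$ as soon as some $\im g_t(z_i)<\eta$, and we keep it at $0$ afterwards. Because $R_t\le D_t$,
$$\frac d{dt}\log\frac{g_t'(y)}{\ell_t}=-\frac2{R_t^2}+\frac2{R_tD_t}\le0 ,$$
so that $|N_t|\le\ell_0^{-rs}|V(\theta_t,\bw_t)|$. The coordinate $a$ is bounded on $\Omega_0$, so $N_t=0$ after a deterministic time. By \eqref{eq:V} and Lemma \ref{Lem:life}, $\sup_t|N_t|$ is integrable. By \eqref{eq:V} again, $N_t\to0$ as $t\to T_y<\infty$. Hence $N_0=0$.
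\end{proof}

We come to the main result.

\begin{Thm}\label{Thm:main}
Let $\kappa>0$, let $r,s\ge1$ be integers, and let
$$\rho=2(r-2)-(s-1)\frac\kappa2$$
and $\rho'$ satisfy \eqref{eq:range}. Then every observable $f(x,q,\bz)$ of the fused $\SLE_\kappa(\rho,\rho')$ satisfies
$$\Delta^x_{r,s}(\bar{\mc Z}f)=0$$
in the sense of distributions. Test observables are smooth and satisfy the equation classically.
\end{Thm}
\begin{proof}
{\bf Test observables.} Since $\rho>-2$ we have $r\ge2$, and the force point has charge $\alpha=\alpha_{r-1,s}$. Consider the observable with the same $\Phi$ for $x\le y$. By Proposition \ref{Prop:force}, $\Delta^y_{r-1,s}(\mc Zf)=0$. The restriction of $R^{-\alpha}\mc Zf$ to $R=0$ is the fused function $\bar{\mc Z}f$. Lemma \ref{Lem:fus}, with $C_{r-1,s}\ne0$, shows that it is killed by $\Delta_{r,s}$.

{\bf Borel data.} Keep all spectators in the bulk, and let $\chi$ be a smooth compactly supported function of the initial condition. The map $\Phi\mapsto\int\bar{\mc Z}f\,(\Delta^x_{r,s})^*\chi$ is integration against a finite signed measure. It vanishes on smooth compactly supported functions, hence on bounded Borel functions. Unbounded $\Phi$ are reached by truncation and dominated convergence.

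{\bf Boundary spectators.} By the same argument we may take $\Phi$ continuous with compact support. Replace each boundary spectator $(z,\mu)$ by the bulk point $z^\eps=z+i\eps e^\mu$. In $\Phi$, replace its final state by
$$\big(\re g_T(z^\eps),\ \log(\im g_T(z^\eps)/\eps)\big).$$
This defines a bounded observable $f_\eps$ with bulk spectators only. In the coordinates $(z,\mu)$, a vector field $v$ acts on $z^\eps$ by
$$\re v(z^\eps)\,\partial_z+\frac{\im v(z^\eps)}{\im z^\eps}\,\partial_\mu ,$$
which converges to $v(z)\partial_z+v'(z)\partial_\mu$, locally uniformly with all derivatives. So it suffices to show that $f_\eps\to f$ pointwise.

If $z$ is not swallowed by time $T$, the replaced final state converges to $(g_T(z),\mu+\log g_T'(z))$. Suppose instead that $z$ is swallowed at a time $T_z\le T$, and put $H_t=X_t-g_t(z)$. As $Y_t-g_t(z)$ increases, $R_t$ and $D_t$ are bounded below near $T_z$. There $dH=\sqrt\kappa\,dB+(2/H+O(1))dt$. Since $\log H$ diverges, It\^o's formula forces $\int_0^{T_z}dt/H_t^2=\infty$, that is, $g_t'(z)\to0$ as $t\to T_z$. Since $\im g_t(z^\eps)$ decreases in $t$, it follows that $\im g_T(z^\eps)/\eps\to0$, with the value $0$ if $z^\eps$ is swallowed. The integrand defining $f_\eps$ then vanishes for small $\eps$. We conclude by dominated convergence.
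\end{proof}

We now show that there are no other equations. Let
$$\mc I=\{P\in\mc U:\ P^x(\bar{\mc Z}f)=0\text{ for every observable $f$ of the fused process}\}.$$
This is a left ideal, and $\mc U/\mc I$ is the module generated by the law of the hull.

\begin{Thm}\label{Thm:module}
For all $\kappa>0$ and all $\rho,\rho'$ satisfying \eqref{eq:range}, we have $\mc I=\mc N_{\bar\alpha}$, where $\bar\alpha=(\rho+2)/\kappa$. Thus $\mc U/\mc I$ is the submodule of $\mc F_{\bar\alpha}$ generated by $1$. Explicitly, $\mc I=0$ if \eqref{eq:rho} has no solution in positive integers. Otherwise $\mc I=\mc U\Delta_{r,s}$, where $(r,s)$ is the solution with least $rs$.
\end{Thm}
\begin{proof}
The inclusion $\mc N_{\bar\alpha}\subset\mc I$ follows from (N1), (N3) and Theorem \ref{Thm:main}. For the other inclusion, we show that enough Coulomb functions are observables.

Take boundary spectators $z_1<\dots<z_n<x$ and charges $\lambda_j>1/2$. Let $\psi$ be the Coulomb function of $x,y,q,z_1,\dots,z_n$, and
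$$G=\frac\psi{\mc Z}\prod_je^{h(\lambda_j)\mu_j}.$$
This function is smooth and positive on $\{z_n<x\le y\le q\}$, including where $x,y,q$ collide. By Lemma \ref{Lem:Coulomb}, $\mc LG=0$. So $G$, evaluated along the process, is a local martingale $G_t$, until $T$ or the swallowing time $T'$ of $z_n$.

Weighting by $G_t$ adds the nonnegative drift $\sum_j\kappa\lambda_j/(X_t-g_t(z_j))$ to $X$. When $H_t=X_t-g_t(z_n)$ is small, its drift is now at least $(2+\kappa\lambda_n)/H_t-O(1)$, and $2+\kappa\lambda_n>\kappa/2$. By comparison with a Bessel process of dimension larger than $2$, $z_n$ is not swallowed under the weighted law. By Lemma \ref{Lem:life}, $T<\infty$ under that law. Girsanov's theorem therefore gives
$$G_0=\E\big[G_T\ind_{\{T<T'\}}\big].$$
Since $X_T=Y_T=Q_T$, $G_T$ is a function of $(X_T,\bz_T)$. So $G$ is an observable.

At $y=x$, $\bar{\mc Z}G$ is $\prod_je^{h(\lambda_j)\mu_j}$ times the Coulomb function with charges $\bar\alpha$ at $x$, $\beta$ at $q$ and $\lambda_j$ at $z_j$. On such a function, $\partial_{\mu_j}$ acts as the weight $h(\lambda_j)$. As $n$ and the $\lambda_j>1/2$ are arbitrary, Lemma \ref{Lem:Coulomb} gives $\mc I\subset\mc N_{\bar\alpha}$.
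\end{proof}

\section{Schramm's formula for $\SLE_\kappa(\rho)$}

Let $\kappa\le4$ and $\rho>-2$, and let $\gamma$ be a chordal $\SLE_\kappa(\rho)$ from $(0,0^+)$ to $\infty$ in $\H$. It is a simple curve tending to $\infty$. It avoids $(-\infty,0)$, and almost surely misses any given point other than $0$ \cite{MS}. Let $\Pi(\varphi)$ be the probability that $e^{i\varphi}$ lies to the left of $\gamma$. This is a continuous function of $\varphi\in(0,\pi)$, and $\Pi(0^+)=0$.

\subsection{Differential equations}

With a single bulk point $z=x+\varrho e^{i\varphi}$, the operators \eqref{eq:Ward} act by
$$L^x_{-k}\big(\varrho^{-n}G(\varphi)\big)=\varrho^{-n-k}\big(\sin(k\varphi)\partial_\varphi+n\cos(k\varphi)\big)G(\varphi).$$
So $\Delta^x_{r,s}G=\varrho^{-rs}\mc D_{r,s}G$, where $\mc D_{r,s}=(\sin\varphi)^{rs}\partial_\varphi^{rs}+\cdots$ has trigonometric polynomial coefficients.

\begin{Thm}\label{Thm:Schramm}
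If $\kappa\le4$ and $\rho=2(r-2)-(s-1)\kappa/2>-2$, then $\Pi$ is real-analytic on $(0,\pi)$ and $\mc D_{r,s}\Pi=0$.
\end{Thm}

The case $(r,s)=(2,1)$ is Schramm's \cite{Sch01}. The case $s=1$ is that of the leftmost strand in \cite[Section 6]{DubFus}.

\begin{proof}
Send $0,\infty$ to $x,q$ by a M\"obius map of $\H$. The curve becomes the fused process with $\rho'=\kappa-6-\rho$, and its left side becomes the complement of the hull. Hence $\Pi(\arg\frac{z-x}{q-z})$ is the observable with one bulk spectator and $\Phi=1$, and Theorem \ref{Thm:main} applies to it.

Put $q=\Lambda q'$ with $q'\in(1,2)$, and let $\Lambda\to\infty$. The observable converges in $L^1_{loc}$ to $\Pi(\arg(z-x))$. The terms of $\bar{\mc Z}^{-1}L^x_{-k}\bar{\mc Z}$ involving $q$ have coefficients that tend to $0$ with all their derivatives. So $\mc D_{r,s}\Pi=0$ in the sense of distributions. The leading coefficient does not vanish on $(0,\pi)$ and $\Pi$ is continuous, so $\Pi$ is an analytic solution.
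\end{proof}

For $4<\kappa<8$ there is a corresponding analogue of Cardy's formula. The probability that the curve avoids a given interval of $(-\infty,0)$ is an observable with one boundary spectator, once the far endpoint of the interval is sent to $\infty$. Under \eqref{eq:rho}, it therefore solves an ODE of order $rs$ in the cross-ratio.

\subsection{The entry $(2,2)$}

\begin{Cor}
For $\kappa<4$ and $\rho=-\kappa/2$,
$$\Pi(\varphi)=\frac{\displaystyle\int_0^\varphi(\sin v)^{\frac8\kappa-2}dv+\frac\kappa4\,(\sin\varphi)^{\frac{(4-\kappa)^2}{2\kappa}}\int_\varphi^\pi(\sin v)^{2-\frac\kappa2}dv}{\displaystyle\int_0^\pi(\sin v)^{\frac8\kappa-2}dv}.$$
In particular, $\Pi(\varphi)=(\varphi+\sin\varphi)/\pi$ for $\SLE_2(-1)$.
\end{Cor}
\begin{proof}
Put $\sigma=\tau+\tau^{-1}$. Then
$$\Delta_{2,2}=L_{-1}^4-2\sigma L_{-2}L_{-1}^2+(\sigma^2-4)L_{-2}^2-2(\sigma-3)L_{-3}L_{-1}-3(\sigma-2)L_{-4},$$
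as one checks from \eqref{eq:Fock} and (N2). Let $u=\cot\varphi$ and $w=1+u^2$. On functions $(\im z)^{-n}G(u)$, omitting the powers of $\im z$, we have
$$L_{-1}=-\partial_u,\qquad L_{-2}=-\frac{2u\partial_u+n}w,\qquad L_{-3}=-\frac{(3u^2-1)\partial_u+2nu}{w^2},$$
and $L_{-4}=-4u(u^2-1)w^{-3}\partial_u$ when $n=0$. Let $G=1-\Pi$ and $k=dG/du$. Theorem \ref{Thm:Schramm} becomes
$$w^3k'''+4\sigma uw^2k''+w\big((4\sigma^2-2\sigma+2)u^2+6\sigma-6\big)k'+4u\big((2\sigma-3)u^2+2\sigma^2-4\sigma+1\big)k=0 .$$
For $u\ne0$ the left-hand side equals
\begin{equation}\label{eq:fact}
4u\,(w\partial_w-1+\tau)(w\partial_w-1+\tau^{-1})\big[uwk'+((2\sigma-3)u^2-1)k\big].
\end{equation}
The equation for $G$ has a regular singularity at $u=-\infty$, with exponents $0$, $2/\tau-1$, $2\sigma-4$ and $2\tau-1$ in the variable $1/|u|$. Since $\tau>1$, the last is strictly the largest. So the solutions that are $O(|u|^{1-2\tau})$ at $-\infty$ form a line. That line is spanned by
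$$G_0(u)=\int_{-\infty}^u(1+v^2)^{-\tau}dv-\frac{w^{2-\sigma}}\tau\int_{-\infty}^u(1+v^2)^{\frac1\tau-2}dv .$$
Indeed $G_0$ has this decay, and for $k=G_0'$ the square bracket in \eqref{eq:fact} is $(\tau^{-1}-1)w^{1-\tau}$.

It remains to see that $G$ lies on this line. Let $S(\varphi)=\int_\varphi^\pi\sin^{2\tau-2}/\int_0^\pi\sin^{2\tau-2}$. For $\rho=0$, $S(\arg(g_t(z)-X_t))$ is a martingale \cite{Sch01}. For $\rho<0$ the additional drift moves $X$ to the right and increases the argument, so this process is a bounded supermartingale. If $z$ is to the right of $\gamma$, the argument tends to $0$: it is $\pi$ times the harmonic measure from $z$ of $(-\infty,0)$ and the left side of $\gamma[0,t]$. Hence $0\le G\le S=O(|u|^{1-2\tau})$. So $G$ is a multiple of $G_0$, and $\Pi(0^+)=0$ fixes the constant. Returning to the variable $\varphi$ gives the formula.
\end{proof}

\section{The Kac table}

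Every $c\le1$ is of the form \eqref{eq:param} for some $\tau>0$. The two parameters $\kappa=4/\tau$ and $\kappa=4\tau$ give this central charge, and they share the table along the line $\alpha_{r,s}=0$.

\begin{Cor}\label{Cor:table}
Let $\tau>0$ and $r,s\ge1$. The equation $\Delta_{r,s}(\tau)$ is satisfied, as in Theorem \ref{Thm:main}, by all observables of a fused $\SLE_\kappa(\rho,\rho')$ with
\begin{align*}
\kappa&=4/\tau,&\rho&=2(r-2)-(s-1)\kappa/2,&&\text{if }(r-1)\tau>s-1,\\
\kappa&=4\tau,&\rho&=2(s-2)-(r-1)\kappa/2,&&\text{if }(r-1)\tau<s-1,
\end{align*}
and any $\rho'<\kappa/2-2-\rho$. If $(r-1)\tau=s-1$, it is a consequence of the equation $\partial_xf=0$ of the empty hull.
\end{Cor}
\begin{proof}
In each of the first two cases the inequality says that $\rho>-2$, so Theorem \ref{Thm:main} applies. In the second we use $\Delta_{r,s}(\tau)=\Delta_{s,r}(1/\tau)$. In the last case $\alpha_{r,s}=0=\alpha_{1,1}$, and $\Delta_{r,s}\in\mc N_0=\mc UL_{-1}$ by (N2) and (N3).
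\end{proof}

For irrational $\kappa$, distinct labels give distinct values of $\rho$, and these values are dense in $(-2,\infty)$. The modules $\mc U/\mc I$ are then the irreducible ones. For rational $\kappa$ the admissible values of $\rho$ form an arithmetic progression. The modules are Kac modules in the sense of \cite{MRR}, and they need not be irreducible.

Several of these hulls have descriptions without a Loewner equation. A one-sided boundary of a Brownian excursion from $0$ to $\infty$ in $\H$ is an $\SLE_{8/3}(2/3)$ \cite{LSW}. Here $\tau=3/2$ and $\bar\alpha=1$, and the solutions of \eqref{eq:rho} are $(3,2),(5,5),\dots$. By Theorem \ref{Thm:module}, this curve satisfies the equation $\Delta_{3,2}$ and no equation of lower level, although its weight is also $h_{1,4}$.

More generally, for $8/3<\kappa\le4$, take a one-sided restriction sample of exponent $h>0$ and attach to it the loops of an independent conformal loop ensemble that it meets. The boundary of the union is an $\SLE_\kappa(\rho)$ with $h=h(\bar\alpha)$ \cite{WW}. By Theorem \ref{Thm:module}, it satisfies a BPZ equation exactly when $h=h_{r,s}$ for a label with $(r-1)\tau>s-1$.

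\end{document}
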